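\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate}

\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\N}{\mathbb{N}}
\newcommand*{\Heis}{\mathbb{H}}
\newcommand*{\Hor}{\mathcal{H}}
\newcommand*{\Test}{\mathcal{D}}
\newcommand*{\nil}{\mathfrak{n}}
\newcommand*{\free}{\mathfrak{l}}
\newcommand*{\rel}{\mathfrak{r}}
\newcommand*{\fil}{\mathfrak{f}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Combings of three-manifold groups and nilpotent groups]
{All three-manifold groups are combable,\\ but some nilpotent groups are not}
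\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A synchronous combing contracts a finitely generated group through uniformly quasi-Lipschitz maps. We construct such combings for the Heisenberg groups, for lattices in Sol and for all Baumslag--Solitar groups, and deduce that the fundamental group of every compact three-manifold has one. In particular, a combable group may have exponential Dehn function and cohomology that is not of polynomial growth. We also show that many nilpotent groups have no synchronous combing, because their reduced $\ell_1$-homology is non-zero. For instance, the Heisenberg group over the integers of a number field is combable if and only if the field is totally real.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finitely generated group with a word metric. A \emph{combing} chooses a path from $1$ to each $g\in G$, in such a way that the paths to neighbouring elements are uniformly close at all times. The paths need not be quasi-geodesics. Unless stated otherwise, combings are synchronous; an \emph{asynchronous} combing allows us to reparametrise two paths before comparing them. We ask which groups have a combing. This question goes back to Thurston and the theory of automatic groups \cite{Epstein}, whose original aim was to describe the fundamental groups of three-manifolds. It also matters for group cohomology. Ralf Meyer proves in \cite{Meyer} that a combing of polynomial growth provides cocycles of polynomial growth for all cohomology classes of $G$. This is one of the two hypotheses in the approach of Connes and Moscovici to the Novikov conjecture \cite{CM}.

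The basic test cases are the geometries Nil and Sol. They are the only obstacles to an automatic structure on a three-manifold group, and their Dehn functions exclude the quasi-geodesic combings used in \cite{Epstein}. Martin Bridson constructed asynchronous combings for them in \cite{Bridson93}, and further nilpotent and polycyclic groups are combed asynchronously in \cite{GHR}. Later Bridson found combable groups that are not automatic, including examples with cubic Dehn function \cite{Bridson03}. The nilpotent case remained undecided. Meyer suggests in \cite{Meyer} that non-Abelian nilpotent groups have no combing of polynomial growth. Timothy Riley lists as open problems whether the integral Heisenberg group is combable, which nilpotent groups are, and whether all those of class $c$ have combings of length $O(n^c)$ \cite[Section~4.2]{Riley}. The usual necessary conditions, type $F_\infty$ \cite{Alonso} and an exponential isoperimetric inequality \cite{Gersten}, hold for all nilpotent groups and do not help here.

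Our first main result is that \emph{the fundamental group of every compact three-manifold is combable} (Theorem~\ref{the:three}). For Nil, we construct a combing of quadratic length on each Heisenberg group (Theorem~\ref{the:Heis}). The dilations contract a Heisenberg group through Lipschitz maps, but no two of them are at finite distance. We cut off the vector field that generates them within the class of contact vector fields. Its flow yields a Lipschitz map $\phi$ with bounded image that fixes a neighbourhood of the identity. The combing consists of the conjugates of $\phi$ by dilations.

For Sol, and more generally for $\Z^m\rtimes\Z^k$ with a semisimple action, we retract onto an increasing family of boxes (Theorem~\ref{the:solv}). An additional folding argument combs all Baumslag--Solitar groups (Theorem~\ref{the:BS}). Thus combable groups may have exponential Dehn function, and Meyer's theorem becomes false without its growth hypothesis (Example~\ref{exa:Sol}).

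Our second main result is that \emph{there are finitely generated nilpotent groups with no combing at all}. The Heisenberg group over the ring of integers of a number field is combable if and only if the field is totally real (Corollary~\ref{cor:field}). So it is combable over $\Z[\sqrt2]$ and not over $\Z[\sqrt{-1}]$. We also give an algebraic criterion for non-combability (Theorem~\ref{the:relations}), which applies to generic groups of class two in a large range of ranks. All these groups are asynchronously combable. As far as we know, they are the first groups that separate the two notions.

The obstruction comes from $\ell_1$-homology. Gersten asked whether the reduced $\ell_1$-homology of a group of type $F_\infty$ always vanishes in positive degrees, and Igor Mineyev proved this for combable groups and for geometrisable closed three-manifolds \cite{Mineyev}. We answer the question negatively by constructing summable $2$-cycles that pair non-trivially with group cohomology. They come from closed integrable forms with non-zero averages in the sense of Pansu and Tripaldi. These authors show in \cite{PT} that such forms exist only in the top degree on Abelian and real Heisenberg groups, and ask about other Lie groups.

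We do not obtain a complete list of the combable nilpotent groups. Our results leave open, for example, the group of unitriangular $4\times4$ matrices over $\Z$ and the free nilpotent group of class two on three generators.

Section~\ref{sec:combings} fixes definitions. Sections \ref{sec:Heis}--\ref{sec:BS} contain the constructions of combings. In Section~\ref{sec:cycles} we explain how differential identities for closed forms produce summable cycles, and in Section~\ref{sec:nilpotent} we find such identities. These last two sections use the constructions only in Corollary~\ref{cor:field}.

\section{Combings of metric spaces}
\label{sec:combings}

We use the formulation of \cite[Definition~3]{Meyer}, allowing spaces that are not discrete. A map $f$ is \emph{$C$-quasi-Lipschitz} if $d(f(x),f(y))\le C(d(x,y)+1)$ for all $x,y$. On a length space, it suffices to bound $d(f(x),f(y))$ for $d(x,y)\le1$. Two maps $f,f'$ are \emph{$C$-close} if $d(f(x),f'(x))\le C$ for all $x$.

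\begin{definition}
Let $X$ be a metric space with base point $\star$, and put $\ell(x)=d(x,\star)$. A \emph{combing} of $X$ is a sequence of maps $f_n\colon X\to X$, $n\in\N$, such that for some $C>0$,
\begin{enumerate}[(1)]
\item $f_0(x)=\star$, and $f_n(x)=x$ for all large $n$, for each $x\in X$;
\item every $f_n$ is $C$-quasi-Lipschitz;
\item $f_n$ and $f_{n+1}$ are $C$-close for every $n$.
\end{enumerate}
Let $L(x)$ be the least integer such that $f_n(x)=x$ for all $n\ge L(x)$. The combing has \emph{quadratic length} if $L=O((\ell+1)^2)$, and \emph{exponential length} if $L=O(e^{K\ell})$ for some $K$.
\end{definition}

For groups this is the notion from the introduction, the paths being $n\mapsto f_n(g)$. The \emph{growth} of a combing in \cite{Meyer} is that of the number $J(x)$ of indices $n$ with $f_n(x)\ne f_{n+1}(x)$. Clearly $J\le L$. We shall need the following standard permanence properties.

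\begin{lemma}
\label{lem:permanence}
\begin{enumerate}[\upshape(a)]
\item Let $i\colon Y\to X$ and $r\colon X\to Y$ be quasi-Lipschitz, with $ri$ close to the identity. A combing of $X$ yields one of $Y$ whose functions $L$ and $J$ are at most $L\circ i+1$ and $J\circ i+1$. In particular, combability is a quasi-isometry invariant.
\item Finite direct products of combable spaces and finite free products of combable groups are combable. Both operations preserve quadratic and exponential length.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $f'_0$ be constant. For $n\ge1$, put $f'_n(y)=y$ if $f_n$ fixes $i(y)$, and $f'_n(y)=rf_ni(y)$ otherwise. These maps are uniformly close to $rf_ni$ and have the required properties.

For direct products, take the products of the combing maps. For a free product $G_1*G_2$, we may assume that the combings of the factors fix $1$. Given a normal form $g_1\dotsm g_k$, follow the combing path of $g_1$ for $L(g_1)$ steps, then the translate of the path of $g_2$, and so on. Two neighbouring elements can be written as $hu$ and $hu'$, where $u,u'$ are neighbours in one factor and the normal form of $h$ does not end in that factor. Their paths agree until the path to $h$ is complete, and continue as $hf_n(u)$ and $hf_n(u')$. So we get a combing. Its length is at most $\sum L(g_j)$, while $\ell(g_1\dotsm g_k)=\sum\ell(g_j)$.
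\end{proof}

By the \v{S}varc--Milnor lemma, we may therefore replace a group by a proper length space on which it acts properly and cocompactly by isometries.

\section{Contact flows and combings of Heisenberg groups}
\label{sec:Heis}

Let $\Heis_m$ be $\R^m\times\R^m\times\R$ with the product
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+y\cdot x'-x\cdot y').
\]
The form $\theta=dz+\sum(x_j\,dy_j-y_j\,dx_j)$ is left invariant. Vectors in its kernel are called \emph{horizontal} and are measured with $g=\sum(dx_j^2+dy_j^2)$. The Carnot--Carath\'eodory distance $d$ is the infimum of the lengths of horizontal paths. It is a proper, left invariant length metric, and the dilation $\delta_\lambda(x,y,z)=(\lambda x,\lambda y,\lambda^2z)$ multiplies it by $\lambda$. On a compact set, $d$ is bounded by a constant times the square root of the Euclidean distance.

Put
\[
p=\sum(x_j^2+y_j^2),\qquad
R=\sum(x_j\partial_{x_j}+y_j\partial_{y_j}),\qquad
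T=\sum(x_j\partial_{y_j}-y_j\partial_{x_j}).
\]
The flow $t\mapsto\delta_{e^t}$ is generated by $E=R+2z\partial_z$. Let
\[
\Omega=\{\abs z\le1,\ p\le1\},\qquad B=\{\abs z<2,\ p<2\}.
\]
Flows of contact vector fields are a familiar source of maps of $\Heis_m$ (see \cite{KR}). We need one with compact support that expands no faster than the dilations.

\begin{lemma}
\label{lem:flow}
There is a smooth vector field $V$ on $\Heis_m$ that equals $E$ on $\Omega$ and vanishes outside $B$, and whose flow $\Phi_t$ is $Ce^t$-Lipschitz for all $t\ge0$, with $C$ independent of $t$.
\end{lemma}

\begin{proof}
Choose a smooth odd function $a$ with $a(z)=z$ on $[0,1]$, $a>0$ on $(0,2)$ and $a=0$ on $[2,\infty)$. Choose a smooth non-increasing function $b$ with $b=1$ on $[0,1]$, $b>0$ on $[0,2)$ and $b=0$ on $[2,\infty)$. Writing $a=a(z)$ and $b=b(p)$, define
\[
V=2a(b-pb')\,\partial_z+a'b\,R+2ab'\,T.
\]
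This equals $E$ on $\Omega$ and $0$ outside $B$. We have $\theta(R)=0$, $\theta(T)=p$, $\iota_Rd\theta=2(\theta-dz)$ and $\iota_Td\theta=-dp$. Hence $\theta(V)=2ab$, and Cartan's formula gives
\[
\mathcal L_V\theta=d(2ab)+2a'b\,(\theta-dz)-2ab'\,dp=2a'b\,\theta.
\]
Thus $\Phi_t$ preserves horizontal vectors.

Let $\kappa(q)$ be the maximum of $\frac12(\mathcal L_Vg)(w,w)$ over the horizontal unit vectors $w$ at $q$. For such a vector,
\begin{equation}
\label{eq:expansion}
\log\abs{D\Phi_t(w)}\le\int_0^t\kappa(\Phi_s(q))\,ds.
\end{equation}
The function $\kappa$ is continuous, equals $1$ on $\Omega$ and vanishes outside $B$. So $K=\{\kappa\ge1\}$ is a compact subset of the open set $B$. We claim that the total time an orbit spends in $K\setminus\Omega$ is bounded independently of the orbit.

Along an orbit,
\[
\dot z=2a(b-pb'),\qquad \dot p=2pa'b.
\]
Hence $\abs z$ never decreases. The times with $\abs z\le1$ therefore form an interval, and $p$ does not decrease on this interval. By compactness, there is $\varepsilon>0$ such that $\abs z$ increases with speed at least $\varepsilon$ on $K\cap\{\abs z\ge1\}$, and $p$ increases with speed at least $\varepsilon$ on $K\cap\{\abs z\le1\le p\}$. Both $\abs z$ and $p$ are less than $2$ on $K$, so an orbit spends time at most $1/\varepsilon$ in each of these two sets. They cover $K\setminus\Omega$, which proves the claim.

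Elsewhere $\kappa\le1$. So the integral in \eqref{eq:expansion} is at most $t+2\varepsilon^{-1}\max\kappa$.
\end{proof}

\begin{theorem}
\label{the:Heis}
Every lattice in $\R^k\times\Heis_{m_1}\times\dotsb\times\Heis_{m_r}$ has a combing of quadratic length.
\end{theorem}

\begin{proof}
The projections onto the balls of radius $n$ comb $\R^k$. By Lemma~\ref{lem:permanence}, it remains to comb $\Heis_m$.

If $q\in\Omega$ and $s\ge0$, the orbit of $E$ from $\delta_{e^{-s}}(q)$ to $q$ stays in $\Omega$, so that $\Phi_s\delta_{e^{-s}}(q)=q$. It follows that for any $q\in\Heis_m$, the point $\Phi_t\delta_{e^{-t}}(q)$ is independent of $t$ as soon as $\delta_{e^{-t}}(q)\in\Omega$. Define
\[
\phi(q)=\lim_{t\to\infty}\Phi_t\delta_{e^{-t}}(q).
\]
This map fixes $\Omega$ pointwise and takes values in $B$. It is $C$-Lipschitz by Lemma~\ref{lem:flow}, and it satisfies $\phi\circ\delta_{e^{-s}}=\Phi_{-s}\circ\phi$.

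Let $f_0$ be constant with value the identity element, and let
\[
f_n=\delta_{\sqrt n}\circ\phi\circ\delta_{1/\sqrt n}\qquad\text{for }n\ge1.
\]
These maps are $C$-Lipschitz. Since $f_n$ fixes $\delta_{\sqrt n}(\Omega)$ and $\Omega$ contains a ball around the identity, $L=O((\ell+1)^2)$. The maps $f_0$ and $f_1$ are close because $B$ is bounded. For $n\ge1$, write $\sqrt{n+1}=e^s\sqrt n$, so that $0<s\le1/(2n)$. Then
\[
f_{n+1}=\delta_{\sqrt n}\circ(\delta_{e^s}\Phi_{-s})\circ\phi\circ\delta_{1/\sqrt n}.
\]
The map $\delta_{e^s}\Phi_{-s}$ moves the points of $B$ by $O(s)$ in the Euclidean metric, hence by $O(\sqrt s)$ in the metric $d$. Therefore $d(f_n(q),f_{n+1}(q))=O(\sqrt{ns})=O(1)$, uniformly in $n$ and $q$.
\end{proof}

The exponent $2$ is optimal for $\Heis_1$: a combing of length $O(\ell^\beta)$ fills loops of length $n$ with area $O(n^{1+\beta})$, and lattices in $\Heis_1$ have cubic Dehn function \cite{Epstein}.

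\section{Solvable groups and three-manifolds}
\label{sec:solv}

In Sol, we shall cut off the horizontal coordinates at about $\pm e^t$ and the height at $\pm t$. Once a horizontal coordinate is confined to a bounded interval, it becomes invisible at heights where that interval is short. The following lemma replaces the cut-off of the height when there are several height functions. Its proof is a standard argument on linear inequalities, in the spirit of \cite{Hoffman}.

\begin{lemma}
\label{lem:heights}
Let $\alpha_1,\dotsc,\alpha_r$ be linear forms on $\R^k$. There are a Lipschitz map $\rho\colon[0,\infty)\times\R^k\to\R^k$ and $C>0$ such that $\rho(0,h)=0$, $\rho(t,h)=h$ for $t\ge C\abs h$, and
\[
\alpha_i(\rho(t,h))\ge\min\{\alpha_i(h),t\}\qquad\text{for all }i,t,h.
\]
\end{lemma}

\begin{proof}
Enlarge the list so that it contains the coordinate functions and their negatives, and identify forms with vectors. For $b\in\R^r$ let $P(b)=\{y\mid\alpha_i(y)\ge b_i\text{ for all }i\}$. The set $D$ of those $b$ with $P(b)\ne\emptyset$ is convex. For $b\in D$ let $y(b)$ be the point of least norm in $P(b)$.

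For a linearly independent subfamily $(\alpha_i)_{i\in S}$, let $y_S(b)$ be the vector in its span with $\alpha_i(y_S(b))=b_i$ for $i\in S$. It depends linearly on $b$. Let $D_S$ be the closed convex set of those $b$ for which $y_S(b)$ lies in $P(b)$ and is a non-negative combination of $(\alpha_i)_{i\in S}$. By the Lagrange multiplier rule for linear inequalities and Carath\'eodory's theorem for cones, $y=y_S$ on $D_S$, and the finitely many sets $D_S$ cover $D$. Restricting to line segments, we see that $y$ is Lipschitz on $D$.

Put $\rho(t,h)=y(b)$ with $b_i=\min\{\alpha_i(h),t\}$. This is defined because $h\in P(b)$. If $t=0$, then $0\in P(b)$. If $t\ge\max\alpha_i(h)$, then $P(b)=\{h\}$.
\end{proof}

\begin{theorem}
\label{the:solv}
Let $\Z^k$ act on $\Z^m$ by matrices that are diagonalisable over $\C$. Then $\Z^m\rtimes\Z^k$ has a combing of exponential length.
\end{theorem}

\begin{proof}
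We can split $\R^m=\bigoplus E_i$ into Euclidean lines and planes so that $h\in\Z^k$ acts on $E_i$ as a similarity of ratio $e^{\alpha_i(h)}$, for linear forms $\alpha_i$. Our group acts properly and cocompactly by isometries on
\[
X=\R^m\times\R^k,\qquad ds^2=\sum e^{-2\alpha_i(h)}\abs{dv_i}^2+\abs{dh}^2,
\]
by $(w,l)\cdot(v,h)=(w+l\cdot v,l+h)$. We have
\begin{equation}
\label{eq:warped}
d\bigl((v,h),(v',h')\bigr)\le\abs{h-h'}+\sum e^{-\alpha_i(h)}\abs{v_i-v'_i}.
\end{equation}
Conversely, if this distance is at most $1$, then $\abs{h-h'}\le1$ and $\abs{v_i-v_i'}=O(e^{\alpha_i(h)})$.

Let $\pi_t$ be the nearest point projection of $E_i$ onto the ball of radius $e^t-1$, take $\rho$ from Lemma~\ref{lem:heights}, and put
\[
F_t(v,h)=\bigl((\pi_tv_i)_i,\ \rho(t,h)\bigr).
\]
The map $F_0$ is constant. For two points at distance at most $1$,
\[
\abs{\pi_tv_i-\pi_tv_i'}\le\min\{\abs{v_i-v_i'},2e^t\}
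=O\bigl(e^{\min\{\alpha_i(h),t\}}\bigr)=O\bigl(e^{\alpha_i(\rho(t,h))}\bigr).
\]
By \eqref{eq:warped}, the maps $F_t$ are uniformly quasi-Lipschitz.

Since $\rho$ is Lipschitz and $\rho(0,h)=0$, we have $\abs{\rho(t,h)}=O(t)$. Moreover, $\abs{\pi_tv_i-\pi_{t'}v_i}\le\abs{e^t-e^{t'}}$. So \eqref{eq:warped} yields $K\ge1$ such that $F_t$ and $F_{t'}$ are $O(e^{Kt}(t'-t))$-close for $t\le t'\le t+1$. Put $t_n=K^{-1}\log(n+1)$ and $f_n=F_{t_n}$. Then $f_n$ and $f_{n+1}$ are uniformly close.

Finally, a point at distance $\ell$ from the origin satisfies $\abs h\le\ell$ and $\abs{v_i}\le\ell e^{O(\ell)}$. It is fixed by $F_t$ once $t$ exceeds a fixed multiple of $\ell+1$. So the length is exponential.
\end{proof}

\begin{example}
\label{exa:Sol}
Let $A\in\mathrm{SL}_2(\Z)$ with $\abs{\operatorname{tr}A}>2$. The group $G=\Z^2\rtimes_A\Z$ is combable by Theorem~\ref{the:solv}, and its Dehn function is exponential \cite{Epstein}. It also carries a cohomology class of exponential growth, an observation that goes back to Gromov (see \cite{JOR}). We recall the reason. The formula
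\[
\varphi\bigl((v,s),(w,t)\bigr)=\det(v,A^sw)
\]
defines a $2$-cocycle. Any cohomologous cocycle $\psi$ satisfies $\psi(v,w)-\psi(w,v)=2\det(v,w)$ for $v,w\in\Z^2$. The elements $v=A^je_1$ and $w=A^{-j}e_1$ have word length at most $2j+1$, and their determinant grows exponentially in $j$. So $\psi$ does not have subexponential growth. By \cite[Corollary~8]{Meyer}, a combing of subexponential growth would provide such a representative for every class. Hence $G$ has no combing of subexponential growth.
\end{example}

\begin{theorem}
\label{the:three}
The fundamental group of a compact connected three-manifold $M$ has a combing of exponential length.

Suppose that $M$ is orientable. If no prime summand is a closed Sol manifold, then $\pi_1M$ has a combing of quadratic length. Otherwise, it has no combing of subexponential growth.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:permanence}(a), we may pass to the orientation cover. After capping off boundary spheres, $\pi_1M$ is the free product of the fundamental groups of the prime summands. By geometrisation \cite{MT} and \cite[Theorem~12.4.7]{Epstein}, such a summand has an automatic fundamental group unless it is a closed Nil or Sol manifold. Automatic groups have combings of linear length. The group of a closed Nil manifold is virtually a lattice in $\Heis_1$, and that of a closed Sol manifold is virtually a group as in Example~\ref{exa:Sol}. The existence statements now follow from Theorems \ref{the:Heis} and~\ref{the:solv} and Lemma~\ref{lem:permanence}. Since a free factor is a retract, the last statement follows from Example~\ref{exa:Sol} and Lemma~\ref{lem:permanence}(a).
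\end{proof}

\section{Folding horoballs and Baumslag--Solitar groups}
\label{sec:BS}

The model space of a Baumslag--Solitar group consists of pieces of hyperbolic planes that branch along horocycles. We can again retract it onto bounded sets. However, the retractions jump when a new branch is included, and we need a way to move a horoball from one branch to another.

Let $\Hor=[0,\infty)\times\R$ with the metric $ds^2+e^{-2s}d\xi^2$, and let $\partial\Hor=\{0\}\times\R$. The analogues of \eqref{eq:warped} and its converse hold in $\Hor$.

\begin{lemma}
\label{lem:fold}
Let $j^-,j^+\colon\Hor\to X$ be $\Lambda$-Lipschitz maps to a metric space that are $\Lambda$-close on $\partial\Hor$. There are maps $j_y\colon\Hor\to X$ for $y\in\Z$, and $C$ depending only on $\Lambda$, such that:
\begin{enumerate}[\upshape(1)]
\item $j_y$ is $C$-quasi-Lipschitz and $C$-close to $j_{y+1}$;
\item $j_y$ is $\Lambda$-close to $j^+$ on $\partial\Hor$;
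\item on any bounded set, $j_y=j^-$ for $y\ll0$ and $j_y=j^+$ for $y\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first collapse the ray $\xi=y$ to its end point while fixing $\partial\Hor$. For $(s,\xi)\in\Hor$ and $y\in\Z$ put
\[
m=\log\max\{e^s,\abs{\xi-y}\},\qquad\tau=\max\{s,3s-m\},
\]
so that $s\le m$ and $s\le\tau\le2m$. Define
\[
g_y(s,\xi)=
\begin{cases}
(\tau,\xi)&\text{if }\tau\le m,\\
(2m-\tau,y)&\text{if }\tau>m,
\end{cases}
\qquad
j_y(s,\xi)=
\begin{cases}
j^-g_y(s,\xi)&\text{if }\xi\ge y,\\
j^+g_y(s,\xi)&\text{if }\xi<y.
\end{cases}
\]
If $m\ge2s$, then $g_y(s,\xi)=(s,\xi)$. This proves (2) and (3).

For (1), let $(s',\xi')$ have distance at most $1$ from $(s,\xi)$ and let $\abs{y-y'}\le1$. Then $\abs{s-s'}\le1$ and $\abs{\xi-\xi'}=O(e^s)$. Hence $m-m'$ and $\tau-\tau'$ are bounded. We claim that $g_y(s,\xi)$ and $g_{y'}(s',\xi')$ are at bounded distance. If both are given by the first formula, this follows from $\tau\ge s$. If both are given by the second one, it is clear. In the mixed case, both points have first coordinate $m+O(1)$, and their second coordinates differ by $O(e^m)$. This proves the claim.

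It remains to consider the case where $j_y(s,\xi)$ and $j_{y'}(s',\xi')$ use different maps $j^\pm$. Then $\abs{\xi-y}\le\abs{\xi-\xi'}+1=O(e^s)$. So $m=s+O(1)$ and $\tau=2m+O(1)$. It follows that $g_y(s,\xi)$ is at bounded distance from $(0,y)$: this is clear if $\tau>m$, and $\tau\le m$ forces $m=O(1)$. Since $j^-(0,y)$ and $j^+(0,y)$ are within distance $\Lambda$, we obtain (1).
\end{proof}

\begin{theorem}
\label{the:BS}
The group $G=\langle a,b\mid ba^pb^{-1}=a^q\rangle$ is combable for all non-zero integers $p,q$.
\end{theorem}

\begin{proof}
If $\abs p=\abs q$, then $G$ is automatic \cite{Epstein}. Otherwise, let $T$ be the Bass--Serre tree, with edges of length $\kappa=\bigl|\log\abs{q/p}\bigr|$. Let $G$ act on $\R$ by $a(x)=x+1$ and $b(x)=qx/p$. Let $h\colon T\to\R$ be affine on edges, with $h(g\langle a\rangle)$ the logarithm of the absolute value of the slope of $g$. The diagonal action on
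\[
X=T\times\R,\qquad ds^2=dt^2+e^{-2h(t)}dx^2,
\]
is isometric, proper and cocompact. Again we have the analogues of \eqref{eq:warped} and its converse. Below, ``uniformly'' refers to constants that depend only on $p$ and $q$.

For each vertex $v$, choose a ray $u_v\colon[0,\infty)\to T$ starting at $v$ with $h(u_v(s))=h(v)+s$. Given $R\ge0$, let $\sigma_v(t)$ be the point of the interval $[0,\log(1+Re^{-h(v)})]$ nearest to $h(t)-h(v)$, and let $x_R$ be the point of $[-R,R]$ nearest to $x$. For a finite subtree $S$, define
\[
F_{S,R}(t,x)=
\begin{cases}
(t,x_R)&\text{if }t\in S,\\
\bigl(u_v(\sigma_v(t)),x_R\bigr)&\text{if }t\notin S\text{ and }v\in S\text{ is nearest to }t.
\end{cases}
\]
The first component is $1$-Lipschitz in $t$ and has height at least $\min\{h(t),\log R\}$. Also $\abs{x_R-x'_R}\le\min\{\abs{x-x'},2R\}$. As in the proof of Theorem~\ref{the:solv}, the maps $F_{S,R}$ are therefore uniformly quasi-Lipschitz. The map $F_{S,R}$ fixes $S\times[-R,R]$. For fixed $S$, it depends continuously on $R$ in the supremum metric, because all its values have height at least $\min_Sh$.

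Now fix $R$ and let $S'$ be obtained by adding an edge $[v,v']$ to $S$, with $v\in S$. Let $T'$ be the subtree of points whose nearest point in $S'$ is $v'$. Define $k\colon T'\times\R\to\Hor$ and $j^\pm\colon\Hor\to X$ by
\begin{gather*}
k(t,x)=\bigl(\sigma_{v'}(t),e^{-h(v')}x_R\bigr),\\
j^-(s,\xi)=\bigl(u_v(s),e^{h(v')}\xi\bigr),\qquad
j^+(s,\xi)=\bigl(u_{v'}(s),e^{h(v')}\xi\bigr).
\end{gather*}
The map $k$ is uniformly quasi-Lipschitz by the same estimate as before. It has bounded image and maps $\{v'\}\times\R$ into $\partial\Hor$. Lemma~\ref{lem:fold} applies to $j^\pm$ with $\Lambda=e^\kappa$. On $T'\times\R$ we have $F_{S',R}=j^+k$, while $F_{S,R}$ is $\kappa$-close to $j^-k$ because $\abs{\sigma_v-\sigma_{v'}}\le\kappa$. Outside $T'\times\R$, the maps $F_{S,R}$ and $F_{S',R}$ differ only over the new edge, where they are $2\kappa$-close.

For $y\in\Z$, consider the map that equals $j_yk$ on $T'\times\R$ and $F_{S',R}$ elsewhere. It is uniformly quasi-Lipschitz, since the two formulas are $\Lambda$-close on the separating line $\{v'\}\times\R$. As $y$ runs through a long finite interval, we obtain a chain from $F_{S,R}$ to $F_{S',R}$ in which consecutive maps are uniformly close. All these maps fix $S\times[-R,R]$.

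Exhaust $T$ by subtrees $S_0\subset S_1\subset\dotsb$, starting with a vertex and adding one edge at a time. Join $F_{S_i,i}$ to $F_{S_i,i+1}$ by increasing $R$ in small steps, and then to $F_{S_{i+1},i+1}$ by the chain above. Every map used at this stage fixes $S_i\times[-i,i]$, and $F_{S_0,0}$ is constant. The concatenation of all these chains is a combing of $X$.
\end{proof}

\section{Summable cycles and averages of closed forms}
\label{sec:cycles}

From now on, functions and forms have complex values. Taking real and imaginary parts gives the corresponding statements over $\R$.

Let $G$ be a finitely generated group. A \emph{summable $j$-chain} is an absolutely summable function on $G^{j+1}$ that is supported on tuples of uniformly bounded diameter. These chains form a complex under the simplicial boundary map. Up to degenerate simplices, it is the complex $\ell_1C_\bullet(G)$ of \cite{Meyer}, and it computes $H_*(G;\ell_1(G))$. A $G$-invariant cocycle $\varphi\colon G^{j+1}\to\C$ is bounded on tuples of bounded diameter, so that it pairs with summable chains. We call a summable cycle $z$ of degree $j\ge1$ \emph{essential} if $\langle\varphi,z\rangle\ne0$ for some invariant cocycle $\varphi$.

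The pairing with $\varphi$ is continuous and kills boundaries. Hence an essential cycle survives in the separated quotient of $H_j(G;\ell_1(G))$, which is the \emph{reduced $\ell_1$-homology}. The following is a form of Mineyev's vanishing theorem \cite{Mineyev}. We include the proof to make clear that it needs no bound on the length.

\begin{proposition}
\label{pro:Mineyev}
A combable group has no essential summable cycle.
\end{proposition}

\begin{proof}
Let $z$ be a summable $j$-cycle with $j\ge1$, and let $\varphi$ be an invariant cocycle. Each $f_n$ is close to a constant map and thus has finite image. So $(f_n)_*z$ is a cycle of finite support. It is the boundary of a finite chain, namely its cone. Therefore
\[
\sum z(g_0,\dotsc,g_j)\,\varphi\bigl(f_n(g_0),\dotsc,f_n(g_j)\bigr)=0.
\]
The second factor is bounded on the support of $z$, uniformly in $n$, because the $f_n$ are uniformly quasi-Lipschitz. It converges pointwise to $\varphi(g_0,\dotsc,g_j)$. Dominated convergence gives $\langle\varphi,z\rangle=0$.
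\end{proof}

Let $N$ be a \emph{Carnot group}, that is, a simply connected nilpotent Lie group whose Lie algebra is graded and generated in degree $1$. It has dilations $\delta_\lambda$, which scale its Carnot--Carath\'eodory metric by $\lambda$ and its Haar measure by $\lambda^\nu$ for some $\nu>0$. Every lattice $G$ in $N$ is asynchronously combable: use the paths $t\mapsto\delta_t(g)$, $0\le t\le1$, discretised separately for each $g\in G$.

Let $\nil$ be the complexified Lie algebra, viewed as left invariant vector fields, and let $U$ be its enveloping algebra, viewed as left invariant differential operators. This algebra is graded and generated in degree $1$. We write $I^m$ for its part of degree at least $m$, and $I=I^1$. Let $\Test=C_c^\infty(N)$. For $\psi\in\Test$ and $u\in C^\infty(N)$ put
\[
\langle\psi,u\rangle_\lambda=\int_N\psi(x)\,u(\delta_\lambda x)\,dx,
\qquad D\psi=2^{-\nu}\,\psi\circ\delta_{1/2}.
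\]
If $P\in U$ is homogeneous of degree $m$, so is its transpose $P^t$, and
\begin{equation}
\label{eq:scaling}
\langle P^t\psi,u\rangle_\lambda=\lambda^m\langle\psi,Pu\rangle_\lambda,
\qquad
\langle D\psi,u\rangle_\lambda=\langle\psi,u\rangle_{2\lambda}.
\end{equation}
Fix a basis $(e_a)$ of $\Lambda^2\nil$. A smooth $2$-form $\gamma$ and $c\in\Lambda^2\nil$ give a function $\gamma(c)$ on $N$. We put $\abs\gamma=\sum\abs{\gamma(e_a)}$.

\begin{definition}
A homogeneous operator $P\in U$ of degree $m$ is \emph{negligible} for $c\in\Lambda^2\nil$ if there are $Q_a\in I^{m+1}$ such that $P\gamma(c)=\sum_aQ_a\gamma(e_a)$ for every closed smooth $2$-form $\gamma$.
\end{definition}

Enough negligible operators force the averages of $\gamma(c)$ over large balls to converge, at a rate that is uniform for bounded closed forms $\gamma$. The limit will be our cycle.

\begin{proposition}
\label{pro:cycle}
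Let $c\in\Lambda^2\nil$, and let $\alpha$ be a closed left invariant $2$-form with $\alpha(c)=1$. Suppose that there is $\psi\in\Test$ with $\int\psi=1$ such that $D\psi-\psi$ is a finite sum $\sum P_i^t\psi_i$, where $\psi_i\in\Test$ and each $P_i$ is negligible for $c$. Then every lattice $G$ in $N$ has an essential summable $2$-cycle.
\end{proposition}

\begin{proof}
Let $m_i$ be the degree of $P_i$, and let $Q_{ia}\in I^{m_i+1}$ be as in the definition. For any smooth $2$-form $\gamma$ and $\lambda\ge1$, put
\[
A_\lambda(\gamma)=\langle\psi,\gamma(c)\rangle_\lambda,\qquad
B_\lambda(\gamma)=\sum_{i,a}\lambda^{m_i}\langle\psi_i,Q_{ia}\gamma(e_a)\rangle_\lambda.
\]
If $\gamma$ is closed, then \eqref{eq:scaling} gives $A_{2\lambda}(\gamma)-A_\lambda(\gamma)=B_\lambda(\gamma)$. For arbitrary $\gamma$, we may use \eqref{eq:scaling} to move the homogeneous components of $Q_{ia}$ onto $\psi_i$. As their degrees exceed $m_i$, we get $\abs{B_\lambda(\gamma)}\le\int\abs\gamma\,d\mu_\lambda$ for a positive measure $\mu_\lambda$ of total mass $O(1/\lambda)$. Therefore
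\[
\Theta(\gamma)=A_1(\gamma)+\sum_{k=0}^\infty B_{2^k}(\gamma)
\]
is defined for all bounded smooth $2$-forms, and there is a finite measure $\mu$ with
\begin{equation}
\label{eq:mass}
\abs{\Theta(\gamma)}\le\int\abs\gamma\,d\mu.
\end{equation}
For bounded closed $\gamma$, the sum telescopes and $\Theta(\gamma)=\lim A_{2^k}(\gamma)$. In particular, $\Theta(\alpha)=1$. If $\eta$ is a $1$-form of compact support, then $A_\lambda(d\eta)=O(\lambda^{-\nu})$ and hence $\Theta(d\eta)=0$.

The lattice $G$ is cocompact. Choose a partition of unity $(\chi_g)_{g\in G}$ consisting of the left translates of one function in $\Test$. If $\eta$ is a $G$-invariant $1$-form, then $d\eta=\sum d(\chi_g\eta)$ and $\sum\abs{d(\chi_g\eta)}$ is bounded. So $\Theta(d\eta)=0$ in this case as well, by \eqref{eq:mass} and dominated convergence. Define
\[
z(g_0,g_1,g_2)=\Theta(\chi_{g_0}\,d\chi_{g_1}\wedge d\chi_{g_2}).
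\]
This is a summable chain by \eqref{eq:mass}. Since $\sum\chi_g=1$ and $\sum d\chi_g=0$, its boundary has the value $\Theta(d\chi_{g_0}\wedge d\chi_{g_1})=0$ at $(g_0,g_1)$. So $z$ is a cycle.

For an invariant cocycle $\varphi$, we have $\langle\varphi,z\rangle=\Theta(W\varphi)$, where
\[
W\varphi=\sum\varphi(g_0,g_1,g_2)\,\chi_{g_0}\,d\chi_{g_1}\wedge d\chi_{g_2}.
\]
This is the usual formula for the de Rham isomorphism from $H^2(G;\C)$ to the cohomology of the aspherical manifold $G\backslash N$. So we may choose $\varphi$ with $W\varphi=\alpha+d\eta$ for a $G$-invariant form $\eta$. Then $\langle\varphi,z\rangle=1$.
\end{proof}

The functional $\Theta$ is integration against a closed integrable form of degree $\dim N-2$. The equation $\Theta(\alpha)=1$ says that the averaging pairing of \cite{PT} is non-zero in this degree.

\section{Nilpotent groups without combings}
\label{sec:nilpotent}

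For a commutative ring $A$, let $\Heis(A)$ be $A^3$ with the product
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').
\]
Thus $\Heis(\R)\cong\Heis_1$, and $\Heis(\C)$ is a Carnot group of real dimension $6$ with $\nu=8$. On the latter, one coefficient of any bounded closed $2$-form is nearly holomorphic at large scales, and we can use a mean value property.

\begin{theorem}
\label{the:complex}
Every lattice in $\Heis(\C)$ has an essential summable $2$-cycle. Hence its reduced $\ell_1$-homology is non-zero, and it is not combable.
\end{theorem}

\begin{proof}
The Lie algebra $\nil$ is spanned by the holomorphic vector fields $X=\partial_x$, $Y=\partial_y+x\partial_z$, $Z=[X,Y]=\partial_z$ and their conjugates. Let $c=X\wedge Z$ and $\alpha=dx\wedge(dz-x\,dy)$. This form is closed and left invariant, and $\alpha(c)=1$.

Let $W$ be $\bar X$ or $\bar Y$. It commutes with $X$, $Y$ and $Z$. If $\gamma$ is closed, the equations $d\gamma(W,X,Z)=0$ and $d\gamma(W,X,Y)=0$ read
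\begin{align*}
W\gamma(X,Z)&=X\gamma(W,Z)-Z\gamma(W,X),\\
\gamma(W,Z)&=X\gamma(W,Y)-Y\gamma(W,X)-W\gamma(X,Y).
\end{align*}
Substituting the second into the first gives
\[
W\gamma(c)=X^2\gamma(W,Y)-(XY+Z)\gamma(W,X)-XW\gamma(X,Y).
\]
The operators on the right have degree $2$. So $\bar X$ and $\bar Y$ are negligible for $c$.

Choose $\psi\in\Test$ of integral $1$ that depends only on $\abs x$, $\abs y$ and $\abs z$, and put $\psi_\lambda=\lambda^{-8}\psi\circ\delta_{1/\lambda}$. The vector field $E=x\partial_x+y\partial_y+2z\partial_z$ satisfies $E\psi_\lambda=\bar E\psi_\lambda$. Hence
\begin{align*}
-\tfrac12\lambda\,\partial_\lambda\psi_\lambda
&=\tfrac12(8+E+\bar E)\psi_\lambda=(4+\bar E)\psi_\lambda\\
&=\bar X(\bar x\psi_\lambda)+\bar Y(\bar y\psi_\lambda)
+\bar Z\bigl((2\bar z-\bar x\bar y)\psi_\lambda\bigr).
\end{align*}
Use $\bar Z=\bar X\bar Y-\bar Y\bar X$, divide by $\lambda$, and integrate over $1\le\lambda\le2$. This shows that $D\psi-\psi\in\bar X\Test+\bar Y\Test$. Since $W^t=-W$, Propositions \ref{pro:cycle} and~\ref{pro:Mineyev} apply.
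\end{proof}

\begin{corollary}
\label{cor:field}
Let $\mathcal O_K$ be the ring of integers of a number field $K$. The group $\Heis(\mathcal O_K)$ is combable if and only if $K$ is totally real.
\end{corollary}

\begin{proof}
If $K$ has $r_1$ real and $r_2$ complex places, then $\Heis(\mathcal O_K)$ is a cocompact lattice in $\Heis(\R)^{r_1}\times\Heis(\C)^{r_2}$. For $r_2=0$, use Theorem~\ref{the:Heis}. For $r_2>0$, this product retracts onto $\Heis(\C)$. By Lemma~\ref{lem:permanence}(a), a combing would induce one on the lattice $\Heis(\Z[\sqrt{-1}])$, contradicting Theorem~\ref{the:complex}.
\end{proof}

The obstruction does not depend on a complex structure. Return to a general Carnot group $N$ and write $\nil=\free/\rel$, where $\free$ is the free Lie algebra on the degree $1$ part $V$ of $\nil$. A \emph{defining relation} is a homogeneous element of $\rel$ that is not in $[\free,\rel]$. The link between such relations and $2$-forms is also exploited by Rumin in \cite{Rumin}. Let $\fil_k$ be the complex model filiform Lie algebra of class $k$. It has a basis $x,y_1,\dotsc,y_k$ with $[x,y_i]=y_{i+1}$ for $i<k$, the remaining brackets being zero. Thus $\fil_2$ is the Heisenberg algebra.

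We need a finiteness criterion for modules, analogous to Tanaka's criterion for prolongations of graded Lie algebras \cite{Tanaka}.

\begin{lemma}
\label{lem:module}
A finitely generated graded $U$-module $M$ of infinite dimension has a one-dimensional quotient on which $\nil$ acts non-trivially.
\end{lemma}

\begin{proof}
We first show that $M$ is finite-dimensional if $M_0=M/[\nil,\nil]M$ is, by induction on $\dim[\nil,\nil]$. The Abelian case is trivial. Otherwise, choose a non-zero homogeneous central element $Z\in[\nil,\nil]$. By induction, $M/ZM$ is finite-dimensional. Since the grading of $M$ is bounded below, $M$ is finitely generated over $\C[Z]$. On the finite-dimensional $\nil$-module $M/(Z-1)M$, the element $Z$ acts as the identity. Being a sum of commutators, it also has trace zero. So this module vanishes. Hence $M$ is a torsion module over $\C[Z]$ and has finite dimension.

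Under our hypothesis, $M_0$ is therefore an infinite-dimensional, finitely generated module over the polynomial algebra on $V$. Its support contains a point $\xi\ne0$ of $V^*$. By Nakayama's lemma, it has a one-dimensional quotient on which $V$ acts through $\xi$.
\end{proof}

\begin{theorem}
\label{the:relations}
Let $N$ be a Carnot group with complexified Lie algebra $\nil$. Suppose that, for some $w\ge3$, the algebra $\nil$ has a defining relation of degree $w$ and does not surject onto $\fil_{w-1}$. Then every lattice in $N$ has an essential summable $2$-cycle and is not combable.
\end{theorem}

\begin{proof}
The ideal $\rel$ is finitely generated because it contains all of $\free$ in high degrees. So $\rel/[\rel,\rel]$ is a finitely generated graded $U$-module. Let $M$ be its quotient by the submodule generated by the elements of degree less than $w$. We claim that $M$ is finite-dimensional.

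If not, Lemma~\ref{lem:module} gives a one-dimensional quotient of $M$ with a character $\xi\ne0$. Dividing $\free$ by the kernel of the resulting map $\rel\to\C$, we get a Lie algebra $\mathfrak e$ with an ideal $\C y$, such that $\mathfrak e/\C y=\nil$ and $[e,y]=\xi(e)y$. Choose $e_1\in\mathfrak e$ with $\xi(e_1)=1$. The generalised kernel $\mathfrak e_0$ of $\operatorname{ad}e_1$ is a subalgebra complementary to $\C y$. So the formula $e+ty\mapsto\xi(e)x+ty$, for $e\in\mathfrak e_0$, maps $\mathfrak e$ onto the two-dimensional Lie algebra with $[x,y]=y$. The composite surjection from $\free$ kills the elements of $\rel$ of degree less than $w$. On $V$ it has the form $v\mapsto\xi(v)x+\eta(v)y$, with $\xi$ and $\eta$ linearly independent. It sends $[v_1,[v_2,\dotsc,[v_{k-1},v_k]\dotsc]]$ to
\[
\xi(v_1)\dotsm\xi(v_{k-2})\,(\xi\wedge\eta)(v_{k-1},v_k)\,y.
\]
The surjection $\free\to\fil_{w-1}$ with $v\mapsto\xi(v)x+\eta(v)y_1$ obeys the same formula with $y_k$ in place of $y$ for $2\le k<w$, and it vanishes in degrees $k\ge w$. So it kills $\rel$ and factors through $\nil$. This contradicts the hypothesis and proves the claim.

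Let $\gamma$ be a closed $2$-form. The equation $d\gamma=0$ is the Jacobi identity for the bracket
\[
[(X,u),(Y,u')]=\bigl([X,Y],\,Xu'-Yu+\gamma(X,Y)\bigr)
\]
on $\nil\oplus C^\infty(N)$. Extend $v\mapsto(v,0)$ to a homomorphism $a\mapsto(\bar a,\rho_\gamma(a))$ on $\free$, where the bar now denotes the image in $\nil$. Then $\rho_\gamma$ is determined by
\begin{equation}
\label{eq:rho}
\rho_\gamma|_V=0,\qquad
\rho_\gamma([a,b])=\bar a\,\rho_\gamma(b)-\bar b\,\rho_\gamma(a)+\gamma(\bar a,\bar b).
\end{equation}
By induction on the degree, each value of $\rho_\gamma$ is obtained by applying operators in $U$, independent of $\gamma$, to the coefficients of $\gamma$. Moreover, \eqref{eq:rho} shows that $\rho_\gamma$ induces a $U$-linear map on $\rel/[\rel,\rel]$.

Let $r$ be a defining relation of degree $w$. Separating the constant terms of the operators, we find $c\in\Lambda^2\nil$ and $R_a\in I$ such that, for all closed $\gamma$,
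\begin{equation}
\label{eq:leading}
\rho_\gamma(r)=\gamma(c)+\sum_aR_a\gamma(e_a).
\end{equation}
Choose a linear form $\tau$ on $\free$ that vanishes on $V+[\free,\rel]$ and has $\tau(r)=1$. Then $\alpha(\bar a,\bar b)=\tau([a,b])$ defines a closed left invariant form. By \eqref{eq:rho}, $\rho_\alpha(a)$ is the constant function $\tau(a)$. So \eqref{eq:leading} gives $\alpha(c)=1$.

By the claim, $M$ vanishes in degree $w+m$ for some $m\ge1$. If $P\in U$ is homogeneous of degree $m$, then $Pr=\sum Q_ir_i$ in $\rel/[\rel,\rel]$, with $r_i$ of degree less than $w$ and $Q_i\in I^{m+1}$. Hence
\[
P\gamma(c)=\sum_iQ_i\,\rho_\gamma(r_i)-\sum_aPR_a\gamma(e_a).
\]
Thus all homogeneous operators of degree $m$ are negligible for $c$.

Since $U$ is generated in degree $1$, it remains to find $\psi\in\Test$ with $\int\psi=1$ and $D\psi-\psi\in I^m\Test$. A test function of integral zero is the divergence of a compactly supported vector field, and left invariant vector fields preserve Haar measure. Therefore $(D-1)\Test\subseteq I\Test$. For $P$ homogeneous of degree $k$, we have $DP=2^kPD$. It follows that $(D-2^k)I^k\Test\subseteq I^{k+1}\Test$. Starting with any $\psi_0\in\Test$ of integral $1$, we may thus take
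\[
\psi=\prod_{k=1}^{m-1}\frac{D-2^k}{1-2^k}\,\psi_0.
\]
Now apply Propositions \ref{pro:cycle} and~\ref{pro:Mineyev}.
\end{proof}

\begin{example}
A Lie algebra of class two on $d$ generators has the form $\nil=V\oplus(\Lambda^2V)/R$ with $\dim V=d$. Fix the dimension $k$ of $R$ in the range
\[
2d-3\le k<\frac{d^2-1}{3}.
\]
The whole degree $3$ part of $\free$ lies in $\rel$ and has dimension $(d^3-d)/3$, whereas $[V,R]$ has dimension at most $dk$. So there is a defining relation of degree $3$. A surjection onto $\fil_2$ would give a non-zero decomposable form $\xi\wedge\eta$ vanishing on $R$. The absence of such forms is the vanishing resonance condition of \cite{PS}. The decomposable forms make up a projective variety of dimension $2d-4$, and a generic linear subspace of codimension $k\ge2d-3$ misses it.

Thus Theorem~\ref{the:relations} applies for $R$ in a non-empty Zariski open subset of the Grassmannian. The rational points of this set are Zariski dense, and each of them yields finitely generated nilpotent groups of class two that are not combable. The first case is $d=5$, $k=7$, of Hirsch length $8$. For large $d$, the range above covers about two thirds of the possible values of $k$.
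\end{example}

\end{document}
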